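\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,parskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof.]{\textbf{#1} }{\hfill$\blacksquare$}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\EE{{\mathcal E}}

\begin{document}
\title{Convergence of the quadrangulation coded by a Galton--Watson tree to the stable sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quadrangulation coded by a large labelled critical Galton--Watson tree, whose offspring law is attracted by a stable law of index $\alpha\in(1,2]$. We first describe the paths whose label is nearly affine. We then treat arbitrary paths by means of Poisson samples of the tree. It follows that the rescaled quadrangulation converges, with no extraction of a subsequence, to an explicit space homeomorphic to the sphere, as conjectured by Archer, Carrance and M\'enard.
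\end{abstract}

\section{Introduction}
The Cori--Vauquelin--Schaeffer construction turns a labelled plane tree into a quadrangulation of the sphere. When the labelled tree is uniform, so is the quadrangulation. Le Gall \cite{LG13} and Miermont \cite{Mi} proved that it then converges, after rescaling, to the Brownian sphere. The topology of that space had been determined in \cite{LG07} and \cite{LP}.

Many other models have been treated since. Let us mention Marzouk \cite{Ma22} for prescribed face degrees, and Curien, Miermont and Riera \cite{CMR}, who obtained the stable carpets and gaskets as limits of maps with large faces. In those works the limiting distance is identified thanks to an exact symmetry: the vertex from which the labels measure distances is a uniform vertex of the map.

That symmetry is in general lost when the tree is an arbitrary critical Galton--Watson (G-W) tree. Archer, Carrance and M\'enard \cite{ACM} studied this model for offspring laws with a stable tail of index $\alpha\in(1,2)$. They proved that subsequential limits exist and have dimension $2\alpha/(\alpha-1)$. They conjectured that the limit is unique and spherical, and proposed a candidate, the $\alpha$-stable sphere. The present paper proves both parts of that conjecture. It covers also the case $\alpha=2$, where the limit is the Brownian sphere. To our knowledge, the convergence was open even for a general offspring law with finite variance. We use neither the above symmetry nor the theorems of \cite{LG13}, \cite{Mi}.

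Our starting point is the approach of Dram\'e and Pardoux \cite{DP} to the height process of a discontinuous branching process. They approximate it through the G-W forests spanned by denser and denser Poisson samples, which go back to Duquesne and Le Gall \cite{DLG}, and they control the multiple births by a separate argument. We use nested samples to cut the tree into independent cells, and the multiple births again need their own estimate. We show that, when the sample is refined, the part of a path which is not yet under control passes into a bounded number of smaller cells. The main result is Theorem \ref{main}.

Several other tools are borrowed. Pieces with geodesic sides come from \cite{LG13} and \cite{BM}. The bound on their width is in the spirit of \cite{CLG} and \cite{CHN}. The use of independence across scales to compare two metrics is inspired by Gwynne and Miller \cite{GM}. The topological argument is that of \cite{LP}.

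Section 2 introduces the model and its limit. Section 3 studies paths with a nearly affine label. Section 4 deals with arbitrary paths, and Section 5 establishes the convergence. Two facts about the limiting processes are proved in the Appendix.

The letters $c$ and $C$ denote positive constants which may change from line to line, and $x\asymp y$ means $cx\le y\le Cx$. We omit integer parts when they play no role.

\section{Labelled trees and the stable sphere}
\subsection{The discrete model}
Let $\mu$ be a probability on $\mathbb Z_+$ and $\xi$ a random variable. We assume throughout
\[
({\bf H}):\quad\begin{array}{l}
\mu\text{ has mean 1 and is attracted by a stable law of index }\alpha\in(1,2],\\
\xi\in\{-1,0,1\},\quad \E\xi=0,\quad \sigma^2=\E\xi^2>0.
\end{array}
\]
Let $T$ be a G-W tree with offspring law $\mu$, whose edges carry independent copies of $\xi$. The \emph{label} of a vertex is the sum of these variables along its ancestral line, and its \emph{depth} is minus its label. We denote by $T_n$ the tree $T$ conditioned to have $n$ vertices, for those $n$ for which this makes sense. The \emph{forest} $F$ has a root with infinitely many children, which carry independent copies of $T$. A \emph{subtree} always consists of a vertex and all its descendants.

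Let $v(t)$ be the vertex visited by the contour at time $t$, $C(t)$ its height and $L(t)$ its label. Extend the contour of $T_n$ periodically. For each $t$, let $t'$ be the first later time with $L(t')=L(t)-1$, and draw a \emph{chord} from $v(t)$ to $v(t')$. We call $[t,t']$ its \emph{arc}. If $L(t)$ is minimal, the chord goes to an extra vertex $\rho$. The chords form a quadrangulation $Q_n$, with graph distance $d$. A \emph{path} $P$ is a path made of chords, and $|P|$ is its length. For $s\le t$, put
\[ d^\circ(s,t)=d^\circ(t,s)=L(s)+L(t)-2\min_{[s,t]}L.\]
It is classical, see \cite{LG07}, that $d(v(t),\rho)=L(t)-\min L+1$ and
\begin{equation}\label{upper} d(v(s),v(t))\le d^\circ(s,t)+2.\end{equation}
The segment of the tree which joins the ends of a chord is visited during its arc. This gives the \emph{cactus bound}: if $P$ avoids $\rho$, the labels on the segment joining its ends are at least the smallest label on $P$.

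\subsection{The limiting processes}
Let $B_m$ be such that the sum of $m$ independent variables with law $\mu(\cdot+1)$, divided by $B_m$, converges to the stable law with Laplace exponent $\lambda^\alpha$. We set
\[ h_m=m/B_m,\qquad r_m=\sigma\sqrt{h_m},\qquad a=\frac2{\alpha-1}\ge2 .\]
Let $H$ be the associated height process, or its normalized excursion. Given $H$, let $Z$ be the continuous centred Gaussian process with covariance $\min_{[s,t]}H$. It is locally H\"older of any order less than $(\alpha-1)/2\alpha$, see \cite{DLG}.

\begin{proposition}\label{inv}
For $T_n$, the pair $(C(2n\,\cdot)/h_n,L(2n\,\cdot)/r_n)$ converges in law to the normalized pair $(H,Z)$, uniformly on $[0,1]$. For $F$, it converges locally uniformly on $\mathbb R_+$ to the unconditioned pair. Both convergences hold jointly with that of the \L ukasiewicz path.
\end{proposition}
The statement for $T_n$ is due to Duquesne \cite{Du} and Marzouk \cite{Ma20}. For $F$, the convergence of the heights is in \cite{DLG}, Chapter 2, and only the tightness of the labels needs a comment. The first $An$ steps of the \L ukasiewicz path are contiguous to those of a bridge of length $4An$ conditioned to reach its minimum later. By the cyclic shift, they then code consecutive subtrees of a conditioned tree. The labels, measured from the roots of those subtrees, inherit its modulus of continuity up to a factor 2.

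We shall use the standard estimates $\P(m/2\le|T|\le m)\asymp\P(\mathrm{height}(T)\ge h_m)\asymp1/B_m$. We say that $T$ is \emph{$R$-deep} if it has a vertex of depth at least $R$, and we denote by $q(R)$ the probability of this event. Proposition \ref{inv}, applied to the first $B_m$ trees of $F$, and scaling give $B_mq(yr_m)\to cy^{-a}$. So $q$ is regularly varying of index $-a$, and
\begin{equation}\label{q} c(R/r)^{3/2}\le q(r)/q(R)\le C(R/r)^{a+1},\qquad 1\le r\le R.\end{equation}

We write $s\sim_Ht$ if $H_s=H_t=\min_{[s,t]}H$, and we define $\sim_Z$ likewise. A time is a \emph{skeleton time} if its $\sim_H$ class has another element. Such times code a countable union of segments of the limiting tree, along which the label is Brownian. A time $t$ is a \emph{record} if $Z\ge Z_t$ on a left or on a right neighbourhood of $t$. The next Lemma comes from \cite{LP} for $\alpha=2$ and from \cite{ACM2} for $\alpha<2$. We give a proof in the Appendix.

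\begin{lemma}\label{rec}
Almost surely, no skeleton time is a record, the records have Lebesgue measure zero, and the local minima of $Z$ are distinct.
\end{lemma}
Hence the union $\approx$ of $\sim_H$ and $\sim_Z$ is a closed equivalence relation. Each class is either a $\sim_H$ class, or a $\sim_Z$ class with at most three elements.

For the normalized pair, we view $[0,1]$ as a circle. Let $D^\circ(s,t)$ be the smaller of the two values of $Z_s+Z_t-2\min_JZ$, where $J$ is an arc with ends $s$ and $t$. Let
\[ D^*(s,t)=\inf\Big\{\sum_{i=1}^kD^\circ(s_i,t_i):\ k\ge1,\ s_1=s,\ t_k=t,\ t_i\sim_Hs_{i+1}\Big\}.\]
The \emph{$\alpha$-stable sphere} $\mathcal S_\alpha$ is $[0,1]/\{D^*=0\}$, equipped with $D^*$ and the image of Lebesgue measure.

\subsection{Pieces and walls}
A \emph{piece} is a finite family of intervals of contour times. A path is \emph{inside} the piece if each of its arcs is contained in one of the intervals. A subtree is a piece with one interval. A \emph{link} is a pair of times $s,t$ in a common interval, and its \emph{cost} is $d^\circ(s,t)$. A \emph{chain} is a sequence of links, each of which starts at the vertex where the previous one ends.

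The \emph{left wall} of an interval $[t_0,t_1]$ is the set of $t$ with $L(t)=\min_{[t_0,t]}L$. Its \emph{right wall} is the set of $t$ with $L(t)=\min_{[t,t_1]}L$. They \emph{issue from} $v(t_0)$ and $v(t_1)$ respectively. We use the same words for $Z$. A vertex is on a wall if it is visited at such a time. A \emph{crossing} of an interval is a path inside it from one wall to the other.

\begin{lemma}\label{cut}
Let a piece $Q$ be subdivided into pieces $Q_i$, in such a way that any vertex common to two of them is visited at the end of an interval. A path inside $Q$ which meets $w$ walls of the $Q_i$ can be cut into at most $3w+1$ subpaths. Each of them either is inside some $Q_i$, or has its ends joined by a link whose cost is at most its length.
\end{lemma}
\begin{proof}
A chord which is inside no $Q_i$ has both ends on walls. So the path stays inside one $Q_i$ until it first meets a wall. The second subpath goes from there to the last visit of that wall. Two times of a wall form a link, whose cost is the difference of their labels. The third subpath is the next chord. We then repeat, and no wall is used twice.
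\end{proof}

\begin{lemma}\label{row}
Let $S_1,\dots,S_k$ be disjoint subtrees, listed in contour order within an interval. Consider a path inside that interval whose vertices are all non-root vertices of the $S_i$. If it visits $S_i$ and $S_{i'}$, then it contains a crossing of each $S_j$, $i<j<i'$, which has a label smaller than all those of the path.
\end{lemma}
\begin{proof}
No arc of the path covers the interval of $S_j$. So the path enters $S_j$ from one side and, at some passage, leaves it on the other side. The two chords involved have an end on the left and on the right wall of $S_j$.
\end{proof}

\section{Paths with a nearly affine label}
The \emph{line} $i$ is the set of vertices of $T$ of depth $i$ whose strict ancestors have a smaller depth, listed in contour order. Given the rest of the tree, the subtrees rooted on that line are independent copies of $T$, up to a shift of the labels. They contain all the vertices of depth at least $i$. Since $\mu$ is critical and the walk with steps $\xi$ is recurrent, the expected size of each line is 1.

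\subsection{The length of a crossing}
\begin{proposition}\label{width}
Let $\theta\in(0,1/2)$ and $\eps,A>0$. There exists $\eta>0$ such that, for large $R$ and given that $T$ is $R$-deep, the following holds with probability at least $1-\eps$. Every crossing of $T$ whose depths lie in $[\theta R,(1-\theta)R]$ has length at least $\eta R$. If moreover the oscillation of its label is at most $\eta R$, its length exceeds $AR$.
\end{proposition}
\begin{proof}
Let $w_r$ be the least length of a crossing with depths in $[r,4r]$.

{\sc Step 1}. Suppose that $\P(w_r\ge y\mid 5r\text{-deep})\ge p$. We claim that if $R/r$ is large enough, then with conditional probability at least $1-\eps$, every crossing with depths in $[\theta R,(1-\theta)R]$ and oscillation at most $r$ has length at least
\begin{equation}\label{gain} c\,y\,(R/r)^{3/2}.\end{equation}
Here $c$ and the lower bound on $R/r$ depend only on $\theta,\eps,p$.

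Consider the lines $ir\in[\theta R/2,(1-\theta)R]$, and stop at the first one with fewer than $\eps'/q(R)$ vertices. The probability that there is such a line and that $T$ is $R$-deep is at most
\[ q(\theta R/2)\,\frac{\eps'}{q(R)}\,q(\theta R)\le C_\theta\,\eps'q(R).\]
We choose $\eps'=\eps/2C_\theta$. On a larger line, the number of $5r$-deep subtrees with $w_r\ge y$ is binomial, with mean at least $c(R/r)^{3/2}$ by \eqref{q}. The probability that it is less than half its mean on one of these lines is at most $q(\theta R/2)(R/r)\exp(-c(R/r)^{3/2})$.

A crossing as above has its depths in $[(i+1)r,(i+3)r]$ for some $i$. By Lemma \ref{row}, it crosses all the $5r$-deep subtrees of the line $ir$, except perhaps the first and the last. The claim follows.

{\sc Step 2}. We show that for some $c_0>0$ and all large $r$,
\begin{equation}\label{lin}\P(w_r\ge c_0r\mid5r\text{-deep})\ge1/2.\end{equation}
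If two children of the root have descendants of depth 5, then $w_1\ge1$. So Step 1 applies with $r=y=1$, and gives $r_1$ such that $\P(w_r\ge1\mid5r\text{-deep})\ge1/2$ for $r\ge r_1$.

Now apply Step 1 with $p=\eps=1/2$, $\theta=1/5$, $R=5r'$ and $r=[r'/K]$, where $K$ is a large constant. If \eqref{lin} holds for $r$, then $w_{r'}\ge\min(r,2Kc_0r)$ with conditional probability at least $1/2$. Hence \eqref{lin} follows by induction, with $c_0=1/(2Kr_1)$.

{\sc Step 3}. With $r=[\eta R]$ and $y=c_0r$, the bound \eqref{gain} is at least $c\eta^{-1/2}R$. This proves the second assertion. The first follows, since a length is at least the oscillation of the label.
\end{proof}

\subsection{A descending path stays near a wall}
A time $t$ is \emph{$x$-close} to the left wall of $T$ if $L(t)-\min_{[0,t]}L\le x$, and similarly for the right wall.

\begin{proposition}\label{cone}
Let $\theta,\kappa,\eps,A>0$. There exists $\eta>0$ such that, for large $R$, the following holds outside an event of probability $\eps q(R)$. Let $P$ be a path inside $T$ which starts on a wall, with length at most $AR$ and depths in $[\theta R,AR]$. Assume that its label is within $\eta R$ of an affine function whose slope is either $0$ or at most $-\theta$. Then all the visit times of its vertices are $\kappa R$-close to that wall.
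\end{proposition}
\begin{proof}
We treat the left wall. Let $r=[R/K]$, where $K$ will be large. Call a tree \emph{blocking} if it is $5r$-deep, if $w_r\ge c_0r$, and if it has no crossing with depths in $[r,4r]$, oscillation at most $2\eta R$ and length at most $AR$. By \eqref{lin} and Proposition \ref{width}, we can choose $\eta=\eta(K)$ so that $\eta R\le r/2$ and $T$ is blocking with probability at least $q(5r)/4$.

Stage $i$ of $P$ is the part during which the largest depth reached so far goes from $(i+2)r$ to $(i+3)r$. During this stage the depth lies in $[(i+1)r,(i+3)r]$. If the slope is $0$, no blocking subtree of the line $ir$ is crossed. Otherwise the stage has length at most $2r/\theta$. In both cases at most $M=\lceil 2/(c_0\theta)\rceil$ blocking subtrees are crossed.

We now define, without reference to $P$, an initial segment of \emph{allowed} vertices on each line $ir$, for $i\ge i_0=[\theta R/r]-3$. We first allow the descendants of the allowed vertices of the previous line. We then examine the next subtrees one by one, and allow their roots, until $M+2$ blocking ones have been found or the line is exhausted. We call these roots \emph{immigrants}.

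If $P$ starts during stage $i$, no $5r$-deep subtree of the line $ir$ precedes the one which contains its starting point. By Lemma \ref{row} and induction, $P$ stays in allowed subtrees during each stage.

The subtrees examined on a line descend from vertices which were not examined before, so they are fresh independent copies of $T$. Condition on the line $i_0r$ being nonempty. The expected number of immigrants on each line is then at most $4(M+2)/q(5r)$. By Wald's identity, and since lines have mean size 1, the expected number of allowed $(\kappa R/2)$-deep subtrees on a given line of depth at most $(A+\kappa)R$ is at most
\begin{equation}\label{wald} CK\,\frac{q(\kappa R/2)}{q(5r)}\le CK^{-1/2}.\end{equation}
Suppose that a vertex of stage $i$ has a visit time which is not $\kappa R$-close to the wall. Then some allowed subtree of the line $ir$ is $\kappa R$-deep. So there is an allowed $(\kappa R/2)$-deep subtree on the next line whose index is a multiple of $[\kappa R/2r]$. The number of such lines is bounded independently of $K$. Hence the exceptional event has probability at most $Cq(i_0r)K^{-1/2}\le Cq(R)K^{-1/2}$, and it remains to choose $K$.
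\end{proof}

\subsection{Taking the limit}\label{limit}
We shall use several times the following device. To a tight sequence of random variables we adjoin countably many indicator functions. After extraction of a subsequence and use of Skorohod's representation, everything converges a.s., so each indicator is eventually constant.

Consider $F$ along any sequence $m\to\infty$, with times divided by $2m$, and labels and lengths divided by $r_m$. Call \emph{test interval} an excursion interval of $H$ above a positive rational level $h$. It is the limit of subtrees rooted at height $[hh_m]$. Those among the latter whose height exceeds $\eps h_m$ are independent copies of $T$, conditioned on an event of probability of order $q(r_m)$. We adjoin the indicators of the conclusion of Proposition \ref{cone}, for these subtrees and all rational parameters. Then the following holds a.s., along any further subsequence.

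({\bf W}) Suppose that paths of bounded rescaled length are inside the subtrees converging to a test interval $S$, and start on a wall. Suppose that their labels converge to a nonincreasing affine function, which starts strictly below the label of the root of $S$. Then all limits of their visit times lie on that wall of $S$.

Now let $P_m$ be any paths inside $[0,2Am]$, whose rescaled labels converge to an affine function $z$ on $[0,\ell]$, $0\le\ell<\infty$. Along a subsequence, the set of pairs (position along $P_m$, visit time of the vertex at that position) converges for the Hausdorff distance. Let $\Sigma_u$ be the section of the limit at $u\in[0,\ell]$, and $\Sigma=\bigcup_u\Sigma_u$.

\begin{proposition}\label{rigid}
Almost surely, for all such sequences of paths:

(i) if $z$ is constant, then $\Sigma$ is contained in one class of $\approx$;

(ii) if $z$ is strictly decreasing, $0<u<u'\le\ell$, $s\in\Sigma_u$ and $t\in\Sigma_{u'}$, then $s$ and $t$ are records, and $Z\ge Z_t$ between $s$ and $t$.
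\end{proposition}
\begin{proof}
{\sc Step 1}. Let $t\in\Sigma$ not be a skeleton time. The test intervals containing $t$ shrink to $t$. Arbitrarily small ones have a root which is not coded by a time of $\Sigma$. Otherwise, $\Sigma$ being closed, it would cover a segment of the ancestral line of $t$. By the cactus bound, the label between any two points of that segment would be at least the smaller of their labels. This is impossible for a Brownian path.

Take such an interval $S$, and assume that it misses $\Sigma_0$. When $z$ is constant it is enough that it misses some time of $\Sigma$, since the path can be run in either direction. Each visit of $P_m$ to the corresponding subtree begins on a wall. In the limit it begins strictly below the label of the root, since the ends of $S$ are neither records nor in $\Sigma$. By ({\bf W}), $\Sigma\cap S$ is contained in the two walls of $S$.

{\sc Step 2}. Let $z$ be constant. The quotient $[0,A]/\!\approx$ is compact and metrizable. Limits of visit times of equal or adjacent vertices are equivalent, so the image of $\Sigma$ in the quotient is connected.

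This image is also countable. Indeed, the times of a wall with a given label are equivalent, and there are countably many test intervals. Moreover, by the cactus bound, the points coded by $\Sigma$ on a segment of the tree are local minima of the label along that segment, except for the two extreme ones. A countable connected metric space is a point, which proves (i).

{\sc Step 3}. Let $z$ be strictly decreasing. By (i), applied to subpaths of length $o(r_m)$, each $\Sigma_u$ lies in a single class $p(u)$. The map $p$ has a closed graph, so it is continuous. The $u$ for which $p(u)$ is not a skeleton class are dense. Otherwise, by Baire's theorem, $p$ would map an interval into one segment of the tree, on part of which the label would be monotone.

Write $u\to u'$ if $Z\ge z(u')$ between some time of $p(u)$ and some time of $p(u')$. If $u>0$ and $p(u)$ is not a skeleton class, Step 1 shows that $\Sigma_u$ and $\Sigma_{u'}$ meet a common wall for all $u'$ close to $u$. Hence $u\to u'$ for $u'$ slightly larger than $u$.

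If $u\to u'$ and $u<u'$, then $p(u')$ contains a record. By Lemma \ref{rec} it is a $\sim_Z$ class made of records, and not a skeleton class. Consequently $u\to u'\to u''$ implies $u\to u''$. Since the relation is closed, $u\to u'$ holds for all $u'>u$. Starting from values of $u$ arbitrarily close to $0$, we see that no $p(u)$ with $u>0$ is a skeleton class, and (ii) follows.
\end{proof}

\section{Poissonian sampling and arbitrary paths}
\subsection{The cells}
We give the vertices independent uniform variables $U_v$ on $[0,1]$, and say that $v$ is \emph{$m$-marked} if $U_v\le1/m$. In the limit, the marks form a Poisson sample of the height process. The probability $\pi(m)$ that $T$ has a mark satisfies $\pi(m)\asymp1/B_m$. A child is \emph{active} if its subtree has a mark. The \emph{nodes} are the root, the marked vertices, and the vertices with at least two active children. They cut the tree into \emph{$m$-cells} of two kinds.

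A \emph{branch} consists of the segment between a node and the next node in the direction of one of its active children, with everything grafted on the interior of that segment. It is a piece with two intervals. A \emph{sector} consists of a node and a maximal run of its inactive children, with their descendants. It is a piece with one interval.

The \emph{type} of a cell is its kind, together with the number $k$ of children for a sector. Its size $|\mathfrak c|$ is its number of vertices other than nodes. By the product form of the G-W law, the cells are independent given the tree of the nodes and the types, and the law of a cell depends only on its type. A sector is made of $k$ independent trees conditioned to have no mark. A branch has the law of the first branch of $F$, and its length is geometric.

With $e^{-\lambda}=1-1/m$, we have
\begin{equation}\label{size}
\E\, e^{\lambda|\mathfrak c|/2}\le(1-\pi(m))^{-k}\ \text{ for a sector},\qquad
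\E\, e^{\lambda|\mathfrak c|/2}=\frac{1-\varphi(\lambda)}{1-\varphi(\lambda/2)}\le2\ \text{ for a branch}.
\end{equation}
Here $\varphi$ is the Laplace transform of the total size of a vertex with size-biased offspring together with the subtrees of all its children but one.

We need two facts about the cells met by the contour of $F$ up to a time of order $m$. Their number is tight.

({\bf a}) The lengths of the branches, divided by $h_m$, are bounded below in probability. Indeed, the height of the first mark is of order $h_m$, and it is a sum of a tight number of these geometric variables.

({\bf b}) Call \emph{inner} a sector located between the second and the last active child of a node. For inner sectors, $k\pi(m)$ is bounded below in probability. Indeed, given the first two active children, the following ones are active independently, with probability $\pi(m)$.

\subsection{One refinement of the sample}
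We fix $\delta\in(0,1)$, and use two more parameters $\Gamma$ and $\iota$. A \emph{guide} of a path $P$ is a 1-Lipschitz function $z$ on $[0,|P|]$ which is within $\iota$ of the label of $P$. Subpaths inherit the guide. We set
\[ \EE(z)=\min_{b\in\mathbb R}\int(z'(u)-b)^2du .\]
When a path is cut, the sum of these quantities over the subpaths is at most $\EE(z)$. A guided path inside a piece is \emph{cheap} if its ends are joined by a chain of at most three links of the piece, with total cost at most
\[ (1+\delta)|P|+\Gamma\EE(z)+\iota .\]

Let $\Lambda\ge2$. An $m$-cell $\mathfrak c$ is a union of $(m/\Lambda)$-cells, its \emph{subcells}. For a subcell $\mathfrak c'$, let $\mathfrak c\setminus\mathfrak c'$ be the piece obtained by removing the intervals of $\mathfrak c'$. Each of its connected components has at most three intervals. Let $N(\mathfrak c,\mathfrak c')\ge1$ be the least integer such that every guided path inside $\mathfrak c\setminus\mathfrak c'$ can be cut into at most that many subpaths, each of which is cheap in $\mathfrak c\setminus\mathfrak c'$ or inside a subcell.

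Such a path stays in one component, and a shift of the labels is irrelevant. Hence \emph{$N(\mathfrak c,\mathfrak c')$ does not depend on the content of $\mathfrak c'$}.

\begin{proposition}\label{one}
Given $\delta,\Lambda,A,\eps$, there exist $\Gamma$ and $\eta$ with the following property. Let $m$ be large, $1/\eta\le\iota\le\eta r_m$, and let $\mathfrak c$ be a branch, or a sector with $k\pi(m)\le A$. Then with probability at least $1-\eps$, $N(\mathfrak c,\mathfrak c')\le60$ for all subcells $\mathfrak c'$.
\end{proposition}
\begin{proof}
It suffices to consider sequences with $m,\Gamma,\iota\to\infty$ and $\iota/r_m\to0$. We realize $\mathfrak c$ as the first branch of $F$, or as its first $k$ trees on the event that they have no $m$-mark. That event has probability bounded below. We use the coupling of Section \ref{limit}, and include in it the tree of the nodes and the ends of the intervals of the subcells. By ({\bf a}), the intervals of the branches are nondegenerate in the limit, and distinct nodes have distinct limits.

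We must show that, a.s., any sequence of guided paths $P_m$ inside $\mathfrak c\setminus\mathfrak c'$ has a subsequence along which they can be cut as required. We may assume that they are not cheap. Their ends are joined by three links of cost $O(r_m)$, so $|P_m|=O(r_m)$ and $\EE=o(r_m)$. By the Cauchy--Schwarz inequality, the rescaled labels converge along a subsequence to an affine function $z$.

{\sc Step 1}. We begin with an estimate for multiple births. In an inner sector, measure depths from the node. We claim that a.s.\ there is $\eta'>0$ such that, for large $m$ and all $x\in[\iota/2,\eta'r_m]$, the sector is $(4x/\delta)$-deep and has no crossing with least depth $x$ and length at most $2x/\delta$.

For $x\in[2^i,2^{i+1})$, apply Proposition \ref{width} with $R=2^{i+4}/\delta$ and $\theta=\delta/32$. By Lemma \ref{row}, such a crossing is impossible as soon as $C_\delta$ subtrees of the sector are $R$-deep and satisfy the conclusion of that Proposition. By ({\bf b}), we may assume that the sector has at least $\eps'/\pi(m/\Lambda)$ children. For that many trees, the absence of marks has probability at least $1/2$. By \eqref{q}, the failure probability is therefore at most $C\exp(-c(r_m2^{-i})^{3/2})$. The sum over $2^i\le\eta'r_m$ tends to 0 with $\eta'$. We adjoin the corresponding indicators, and the claim follows.

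{\sc Step 2}. Let $z$ be constant. By Proposition \ref{rigid}, $\Sigma$ lies in one class. Suppose first that it is not the class of a node with three or more active children in $\mathfrak c$. Then it meets at most nine limiting intervals. Indeed, a time belongs to at most three of them, a point of the tree other than a node belongs to one subcell, and a node with two active children touches three branches and three sectors. So $P_m$ eventually meets at most 18 walls, and Lemma \ref{cut} gives at most 55 subpaths.

{\sc Step 3}. Suppose now that it is the class of such a node $v$. Since skeleton times are not records, all the walls met by $P_m$ eventually issue from $v$. Let $P'$ be the part of $P_m$ between its first and last vertices on a wall. The two remaining parts are inside subcells. Let $x$ be the least depth on $P'$, measured from $v$.

The ends of $P'$ are joined through $v$ by two links, of total cost at most $|P'|+2\max(x,0)$. So either $P'$ is cheap, or $x>\iota/2$ and $|P'|<2x/\delta$. In the second case $P'$ avoids $v$. Since $x=o(r_m)$, Step 1 shows that $P'$ neither crosses an inner sector of $v$ nor jumps over one. In the cyclic order around $v$, it is thus confined to two consecutive inner sectors and what lies between them. This leaves at most five sectors and four branches, hence 18 walls issuing from $v$. We obtain at most 57 subpaths.

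{\sc Step 4}. Let $z$ be nonconstant. Reversing the paths if necessary, we assume that it decreases. Fix $u\in(0,\ell)$. By Proposition \ref{rigid}, all the times in $\bigcup_{u'\ge u}\Sigma_{u'}$ are records. The ends of the limiting intervals are skeleton times or Poisson times, so they are not records.

A vertex visited in two intervals of $\mathfrak c\setminus\mathfrak c'$ would give, in the limit, a skeleton time or the end of an interval. Hence the part of $P_m$ after $ur_m$ is eventually inside a single interval. By Proposition \ref{rigid} (ii), its ends form a link of cost $(z(u)-z(\ell)+o(1))r_m$, so it is cheap. This remains true if $u=u_m$ tends to 0 slowly enough. The initial part then has a constant limiting label, and Steps 2 and 3 apply to it.
\end{proof}

\subsection{Iteration}
The essential point in Proposition \ref{one} is that the bound 60 does not depend on $\Lambda$.

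\begin{proposition}\label{all}
For each $\delta\in(0,1)$ there exists $\Gamma$ such that, for each $\eps>0$, there exist $N$ and $\eta>0$ with the following property. For large $m$, given $m/2\le|T|\le m$, the following holds with probability at least $1-\eps$. For every path $P$ inside $T$ and every 1-Lipschitz $z$ within $\eta r_m$ of its label, the ends of $P$ are joined by a chain of at most $N$ links of $T$, with total cost at most
\[ (1+\delta)|P|+\Gamma\EE(z)+\eps r_m .\]
\end{proposition}
\begin{proof}
Let $\gamma=(\alpha-1)/4\alpha$ and $p=\lceil6/\gamma\rceil$. A cell \emph{of level $j$} is an $m_j$-cell, where $m_j=m\Lambda^{-j}$ and $0\le j\le n$. For such a cell, put $g(\mathfrak c)=(1+|\mathfrak c|/m_j)^{p+2}$. Let $W(\mathfrak c)$ be the least integer such that every guided path inside $\mathfrak c$ can be cut into at most that many subpaths, each cheap in $\mathfrak c$ or inside a cell of level $n$. Define
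\[ u_j=\sup_{\rm types}\ \frac{\E[W(\mathfrak c)^p\mid\text{type}]}{\E[g(\mathfrak c)\mid\text{type}]},\qquad\text{so that }u_n\le1.\]

{\sc Step 1}. Let $\mathfrak c'$ be a subcell which maximizes $W$. The pieces $\mathfrak c'$ and $\mathfrak c\setminus\mathfrak c'$ have at most 12 walls in all. By Lemma \ref{cut}, $W(\mathfrak c)\le37N(\mathfrak c,\mathfrak c')W(\mathfrak c')$. Therefore
\[ W(\mathfrak c)^p\le37^p\sum_{\mathfrak c'}N(\mathfrak c,\mathfrak c')^pW(\mathfrak c')^p,\]
where the sum is now over all subcells. Given the arrangement and the types of the subcells, $N(\mathfrak c,\mathfrak c')$ is independent of $(W(\mathfrak c'),g(\mathfrak c'))$. Hence, the type of $\mathfrak c$ being fixed,
\begin{equation}\label{recur}
\E W(\mathfrak c)^p\le37^p\,u_{j+1}\,\E\sum_{\mathfrak c'}N(\mathfrak c,\mathfrak c')^pg(\mathfrak c').
\end{equation}

{\sc Step 2}. Let $s=|\mathfrak c|/m_j$ and $G=\sum_{\mathfrak c'}g(\mathfrak c')$. Given the tree $\mathfrak c$, the new marks are independent, with a probability between $1/(2m_{j+1})$ and $1/m_{j+1}$. If there are $\nu$ of them, there are at most $6(\nu+1)$ subcells. Each subcell consists of at most two runs of unmarked vertices in depth-first order. The gaps between marks being geometric,
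\begin{equation}\label{G}\E[G^k\mid s]\le C_{k,p}(1+\Lambda s)^k,\qquad k\ge1.\end{equation}
Lemma \ref{cut} gives $N(\mathfrak c,\mathfrak c')\le13G$ in all cases. Let $\mathcal B$ be the event that some $N(\mathfrak c,\mathfrak c')$ exceeds 60. By \eqref{G}, for any $A\ge1$, the last expectation in \eqref{recur} is at most
\[ C_p\Lambda\,\E g(\mathfrak c)+C_p\frac{\Lambda^{p+1}}A\,\E g(\mathfrak c)+C_p(\Lambda A)^{p+1}\P(\mathcal B,\,s\le A)^{1/2}.\]
The three terms correspond to $\mathcal B^c$, to $\{s>A\}$, and to the rest. Take $A=\Lambda^p$. For a sector, $\P(s\le A)$ is small when $k\pi(m_j)$ is large, since each of its trees has at least $m_j/2$ vertices with probability at least $c\pi(m_j)$. For the other types, Proposition \ref{one} makes $\P(\mathcal B)$ as small as we wish.

So there is $\Gamma=\Gamma(\delta,\Lambda)$, which does not depend on $n$, such that $u_j\le C'_p\Lambda u_{j+1}$. This holds for $\iota=\eta r_m$, with $\eta=\eta(n)$ small and $m$ large. The constant $C'_p$ does not depend on $\Lambda$. We fix $\Lambda\ge C'_p$, and obtain $u_0\le\Lambda^{2n}$. By Markov's inequality, for a cell of level 0,
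\begin{equation}\label{W}\P(W(\mathfrak c)>\Lambda^{\gamma n/2}\mid\text{type})\le\Lambda^{-n}\,\E[g(\mathfrak c)\mid\text{type}].\end{equation}

{\sc Step 3}. Consider the first tree of $F$ which has an $m$-mark. Together with its edge to the root, it is a union of cells of level 0. Their number, and the quantities $k\pi(m)$, are tight. Let $m\to\infty$ and then $n\to\infty$. By \eqref{size}, \eqref{W} and Lemma \ref{cut}, with probability tending to 1, every guided path can be cut into at most $n\Lambda^{\gamma n/2}$ subpaths, each cheap or inside a cell of level $n$.

With probability tending to 1, the intervals of those cells have length at most $n^2\Lambda^{-n}m$, since they lie between consecutive marks. By the H\"older continuity of $Z$, the label oscillates by at most $\Lambda^{-\gamma n}r_m$ on each of them. The ends of a subpath inside such a cell are then joined by two links, of total cost at most $4\Lambda^{-\gamma n}r_m$. Taking $\eta\le\Lambda^{-\gamma n}$, we obtain a chain of cost at most
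\[(1+\delta)|P|+\Gamma\EE(z)+5n\Lambda^{-\gamma n/2}r_m.\]
Removing the edge to the root changes the cost of each link by $O(1)$. Finally, the law of $T$ given $m/2\le|T|\le m$ has a bounded density with respect to the law of $T$ given that it has a mark. The result follows by fixing $n$ large.
\end{proof}

\section{Convergence of the quadrangulation}
We can now prove our main result.
\begin{theorem}\label{main}
Assume $({\bf H})$. As $n\to\infty$, the vertex set of $Q_n$, equipped with the distance $d/r_n$ and the uniform probability, converges in law to $\mathcal S_\alpha$ for the Gromov--Hausdorff--Prokhorov topology.

Almost surely, $D^*(s,t)=0$ if and only if $s\sim_Ht$ or $D^\circ(s,t)=0$, and $\mathcal S_\alpha$ is homeomorphic to the two-dimensional sphere.
\end{theorem}
\begin{proof}
{\sc Step 1}. We recall the known part of the argument, see \cite{LG07} and \cite{ACM}. By \eqref{upper} and Proposition \ref{inv}, the functions $d(v(2ns),v(2nt))/r_n$ are tight for the uniform topology. Along a subsequence they converge, jointly with the coding functions, to a continuous pseudo-distance $D\le D^\circ$. The $i$-th vertex is first visited at time $2i-O(h_n)$. So the measured spaces converge along that subsequence to $[0,1]/\{D=0\}$.

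Moreover $D$ vanishes on $\sim_H$. Indeed, the ends of an excursion of $H$ above a level are approximated by two visits of one vertex. An infinite class comes from a jump of the limiting \L ukasiewicz path, and is the limit of the visit times of a single vertex. Hence $D\le D^*$, and we have to prove the reverse inequality.

{\sc Step 2}. Fix $\delta$, and let $\Gamma$ be given by Proposition \ref{all}. Let $\eps\in(0,1/2)$. Since $H>0$ on $(0,1)$, there is $\eps'>0$ such that, for large $n$ and with probability at least $1-\eps$, at least $\eps'h_n$ subtrees of $T_n$ have a size in $[(1-\eps)n,(1-\eps')n]$.

Let $S$ be the random walk with steps $\mu(\cdot+1)$. By the cyclic lemma, the expected number of subtrees of $T_n$ equal to a given labelled tree $\tau$, up to a shift of the labels, is
\[ n\,\P(T=\tau)\,\frac{\P(S_{n-|\tau|}=0)}{\P(S_n=-1)}.\]
For the sizes considered, the ratio is bounded by the local limit theorem. So the expected number of those subtrees which fail the conclusion of Proposition \ref{all}, with $m=n$ and parameter $\eps''$, is at most $C_{\eps'}\eps''h_n$. We choose $\eps''\le\eps$ small enough. Then, with probability at least $1-2\eps$, one of them satisfies that conclusion.

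We adjoin the indicators of these events for $\eps=2^{-k}$, as in Section \ref{limit}. Almost surely, for every large $k$, the event holds for all large $n$.

{\sc Step 3}. Consider paths of $Q_n$ which avoid $\rho$, whose ends are visited at times converging to $s$ and $t$, and whose rescaled labels converge to a function $z$ on $[0,\ell]$. The proof of Lemma \ref{cut} applies to the interval of the subtree of Step 2 and the complementary arc, and gives at most 13 subpaths. We apply Proposition \ref{all} to those inside the subtree. The oscillation of $Z$ on the complementary arc tends to 0 with $\eps$. For fixed $\eps$ the number of links is bounded, so the chains pass to the limit. Letting $n\to\infty$ and then $\eps\to0$, we obtain
\begin{equation}\label{key} D^*(s,t)\le(1+\delta)\ell+\Gamma\EE(z).\end{equation}
We apply \eqref{key} to the $2^k$ subpaths of equal length and add up. This gives
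\[ D^*(s,t)\le(1+\delta)\ell+\Gamma\|z'-z'_k\|^2_{L^2},\]
where $z'_k$ is the average of $z'$ on each of the $2^k$ intervals. The last term tends to 0 as $k\to\infty$. Since $\delta$ is arbitrary, $D^*(s,t)\le\ell$.

Now take geodesics from $v(2ns)$ to $v(2nt)$. If infinitely many of them pass through $\rho$, then $D(s,t)=Z_s+Z_t-2\min Z\ge D^*(s,t)$. Otherwise their labels, being 1-Lipschitz, converge along a subsequence, and $D^*(s,t)\le\ell=D(s,t)$. Thus $D=D^*$ for every subsequential limit, which proves the convergence.

{\sc Step 4}. On the circle, let $\approx$ be the union of $\sim_H$ and $\{D^\circ=0\}$. By Lemma \ref{rec} it is a closed equivalence relation, and $D^*$ vanishes on it. By scaling, it is enough to prove the converse for the first excursion of the unconditioned process with duration larger than 1.

Consider the quadrangulation coded by the corresponding tree of $F$. If $D^*(s,t)=0$, the argument of Step 1 provides paths of length $o(r_m)$ between vertices visited near $s$ and $t$. If they pass through $\rho$, then $D^\circ(s,t)=0$. Otherwise we cut them along the two walls of the tree, as in Lemma \ref{cut}. In the limit, the subpaths inside the tree have equivalent ends by Proposition \ref{rigid} (i), and $D^\circ$ vanishes between the ends of the others. Hence $s\approx t$.

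The natural map from $[0,1]/\!\approx$ onto $\mathcal S_\alpha$ is therefore a continuous bijection between compact spaces. We conclude by Lemma \ref{moore}.
\end{proof}

\begin{remark}
{\rm If $\mu$ has a finite variance $\varsigma^2>0$, the Theorem says that $Q_n$, with distances multiplied by $(\varsigma/2\sigma^2)^{1/2}n^{-1/4}$, converges to the Brownian sphere. For uniform quadrangulations, $\varsigma^2=2$ and $\sigma^2=2/3$, and we find the factor $(9/8n)^{1/4}$ of \cite{LG13} and \cite{Mi}.}
\end{remark}

\begin{remark}
{\rm As in \cite{DP}, an interaction can be added by a change of probability. Suppose that the law of $T_n$ is multiplied by uniformly integrable densities, and that the coding functions converge under the new laws. Every limiting law of $(H,Z,D)$ is absolutely continuous with respect to the one above. So $D=D^*$ still holds, and the quadrangulations converge.}
\end{remark}

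\section{Appendix}
\subsection{Records of the label process}
\begin{proof}[Proof of Lemma \ref{rec}.]
We use two facts from \cite{DLG}, Chapters 3 and 4. First, under the excursion measure $\mathbf N$, the function $u(x)=\mathbf N(\min Z\le-x)=cx^{-a}$ solves $u''/2=u^\alpha$. Hence $u(x)^{\alpha-1}=a(a+1)/2x^2$. Second, along the ancestral line of a Lebesgue-typical time, the label is a Brownian motion $\beta$. The trees grafted on one side form a Poisson process with intensity $dV\,d\mathbf N$, where $V$ is an independent subordinator with exponent $\lambda^{\alpha-1}$.

Follow this line from a given height, in either direction, over a length $\ell$. The probability that its labels, and those grafted on one side, do not go more than $x$ below the initial label is
\[ \E_x\Big[\exp\Big(-\int_0^\ell\frac{a(a+1)}{2\beta_h^2}\,dh\Big);\ \beta>0\Big]=x^{a+1}\,\E_x\big[Y_\ell^{-a-1}\big]\le C_\ell\,x^{a+1},\]
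where $Y$ is a Bessel process of dimension $2a+3$.

A one-sided neighbourhood of a skeleton time covers one side of a segment of such a line, starting from the point coded by that time. Suppose that the time is a record. Then for some $\ell>0$ and all small $\eps$, the above event occurs with $x=\eps^{2/5}$ from one of the heights in $\eps\mathbb N$. On a line of bounded length, this has probability $O(\eps^{-1+2(a+1)/5})$. Since $a\ge2$, this tends to 0, which proves the first assertion.

A typical time is not a record, since arbitrarily close ancestors have smaller labels and are visited on both sides of it. Finally, a continuous Gaussian process on a compact space, whose increments have positive variance, a.s.\ attains its minimum at a single point (\cite{KP}, Lemma 2.6). We apply this, given $H$, to the part of the tree coded by two disjoint rational intervals. Two equal local minima would then code the same point. They would be both skeleton times and records, which is impossible.
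\end{proof}

\subsection{The quotient of the circle}
\begin{lemma}\label{moore}
Almost surely, the quotient of the circle by $\approx$ is homeomorphic to the sphere.
\end{lemma}
\begin{proof}
We follow \cite{LP}, with classes which may now be infinite. View the sphere as two discs glued along the circle. In the first disc take the convex hulls of the classes of $\sim_H$, and in the second those of the classes of $\{D^\circ=0\}$.

In each disc the hulls are disjoint, and define a closed relation. They also cover the disc. Otherwise some complementary region would have two inequivalent points of the circle on its boundary. A point lying strictly between them in the corresponding tree would give a chord of a hull through that region.

By Lemma \ref{rec}, a nontrivial hull of one disc does not meet a nontrivial hull of the other. We thus obtain a closed equivalence relation on the sphere, with more than one class, whose classes are connected and have connected complements. By Moore's theorem \cite{Mo}, the quotient is a sphere. Each class meets the circle, so this quotient is that of the circle by $\approx$.
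\end{proof}

\end{document}
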